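\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\Q{\mathbb Q}
\def\de{\delta}\def\La{\Lambda}
\def\Rot{\operatorname{Rot}}\def\Id{\operatorname{Id}}
\def\tr{\operatorname{tr}}\def\dv{\operatorname{div}}\def\dist{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{SubLem}[thm]{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{Rem}{Remark}

\begin{document}

\title[Irrational elliptic points attract no orbit]{Irrational elliptic fixed points of smooth area preserving maps attract no orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no orbit converges to an irrational elliptic fixed point of a smooth area preserving map of a surface, or to a non-resonant elliptic equilibrium of a smooth Hamiltonian with two degrees of freedom. There is no arithmetic or twist assumption. This answers a question of Fayad and Krikorian. It follows from an alternative: either the fixed point is accumulated by invariant circles, or it has a hedgehog on which a sequence of iterates converges uniformly to the identity.
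\end{abstract}

\maketitle

\section*{Introduction}

Consider an area preserving diffeomorphism $f$ of a surface, near an elliptic fixed point with irrational rotation number. In suitable coordinates,
$$
(*)\qquad f(0)=0,\qquad Df(0)=\Rot_\alpha,\qquad \alpha/2\pi\notin\Q .
$$
For smooth $f$, KAM theory surrounds the origin with arbitrarily small invariant circles in two situations. The first is when some Birkhoff invariant is not zero \cite{M}. The second is when $\alpha$ is Diophantine, by Herman's last geometric theorem \cite{FK1}.

For Liouville $\alpha$ the circles may be absent, as Anosov and Katok discovered \cite{AK}. Fayad and Saprykina \cite{FS} used their method to produce smooth unstable equilibria in two degrees of freedom, with any Liouville frequency vector whose coordinates have opposite signs. In three or more degrees of freedom they produced equilibria with arbitrary frequency that are not KAM-stable. They observed that their flows are rigid: they return arbitrarily close to the identity. For analytic examples of instability see \cite{Be,F,FPSS}.

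It is natural to ask whether rigidity is a by-product of the method or a feature of every unstable irrational elliptic point. Birkhoff \cite{Bi} attached to an unstable fixed point two continua, made of points that stay close to it in the future and in the past respectively. At a saddle these are the stable and unstable curves. For a holomorphic germ with an irrationally indifferent fixed point, P\'erez-Marco showed that the picture is very different. There is a totally invariant continuum, the \emph{hedgehog}, on which the dynamics is rigid, and no orbit converges to the fixed point \cite{PM1,PM2}. His proofs depend on conformal maps.

In their ICM 2018 survey, Fayad and Krikorian asked whether a smooth area preserving map as in $(*)$ can have an orbit converging to the fixed point \cite[\S3.2]{FK2}. They also asked about hedgehogs in smooth Hamiltonian dynamics \cite[\S4.1]{FK2}. In higher dimension convergent orbits do occur: Fayad, Marco and Sauzin constructed one for a symplectic map of $\R^6$ with a non-resonant elliptic fixed point \cite{FMS}. We show that on surfaces they do not.

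\begin{Main}\label{A}
There is an integer $r$ with the following property. If $f$ is an area preserving diffeomorphism of class $C^r$ as in $(*)$, then no point $x\neq0$ satisfies $f^n(x)\to0$ as $n\to+\infty$ or as $n\to-\infty$.
\end{Main}

The integer $r$ does not depend on $\alpha$. Theorem \ref{A} comes from a description of the orbits that stay near the fixed point.

\begin{definition}
An \emph{invariant circle} is an $f$-invariant Jordan curve that surrounds $0$. For a closed disc $B$ centered at $0$, let
$$\La^\pm(B)=\{x: f^{\pm n}(x)\in B\text{ for all }n\geq0\}.$$
Let $K^\pm(B)$ be the connected component of $0$ in $\La^\pm(B)$. Let $\La_0^+(B)$ be the set of points of $\La^+(B)$ whose forward orbit accumulates on $0$.
\end{definition}

\begin{Main}\label{B}
Let $f$ be as in Theorem \ref{A}. Either every neighborhood of $0$ contains an invariant circle, or the following holds for every small enough $B$.
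\begin{enumerate}
\item $K^+(B)=K^-(B)$. This continuum $K$ satisfies $f(K)=K$, and it either meets $\partial B$ or is a neighborhood of $0$.
\item There is a sequence $Q_n\to\infty$ such that $f^{Q_n}\to\Id$ uniformly on $K\cup\La^+_0(B)$. The origin is the only periodic point in this set.
\end{enumerate}
\end{Main}

For flows, let $I_j=\frac12(x_j^2+y_j^2)$, $j=1,2$.

\begin{Main}\label{C}
Let $H=\omega_1I_1+\omega_2I_2+O^3(x,y)$ be of class $C^\infty$ near $0\in\R^4$, with $\omega_1,\omega_2$ rationally independent. Then no orbit of $H$ other than the equilibrium converges to $0$, in the future or in the past.
\end{Main}

\begin{Rem}
Theorem \ref{A} fails without area preservation, as $z\mapsto e^{i\alpha}z(1-|z|^2)$ shows. It also fails for rational rotation numbers: compose $\Rot_{2\pi/3}$ with the time one map of the Hamiltonian $\operatorname{Re}z^3$. The examples of \cite{AK} show that the second alternative of Theorem \ref{B} occurs.
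\end{Rem}

\begin{Rem}
The question in \cite[\S3.2]{FK2} has another half: can a map as in $(*)$ be topologically mixing? We do not settle it, because our sets $K$ may have empty interior.
\end{Rem}

The closest earlier results concern pseudo-rotations of the disc, that is, maps with a single periodic point. Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} proved that analytic pseudo-rotations are never topologically mixing. Avila and Krikorian announced the almost reducibility of smooth pseudo-rotations close to rotations (see \cite[\S3.1]{FK2}). Like them, we renormalize. Their a priori bounds come from the absence of periodic points, and are not available here.

Our bounds come from the absence of invariant circles. Suppose that an iterate $G$ of $f$ has a very small rotation angle $\de$ at $0$. Near the origin $G$ is extremely close to the flow of an autonomous Hamiltonian with a center. By Moser's theorem, this center must be almost exactly isochronous. We show that an isochronous island cannot run into a saddle, and cannot leave the region where $G$ resembles a flow. It therefore grows until it reaches the boundary of the domain, with estimates that are polynomial in $1/\de$, however small $\de$ is. A trapped orbit cannot cross the outer part of the island, since it would be carried to that boundary. We then repeat the argument inside the island.

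\section{Notations}

\noindent -- $D_R$ is the closed disc of radius $R$ centered at $0$, $\Rot_t$ is the rotation of angle $t$, and $\T=\R/2\pi\Z$.

\noindent -- $u\wedge v$ is the determinant of $u,v\in\R^2$. The Hamiltonian vector field $X_H$ is defined by $X_H\wedge v=dH(v)$, and $\Phi^t_H$ is its flow.

\noindent -- Our statements are local. After cutting off a generating function of $\Rot_{-\alpha}\circ f$, we assume that $f$ is an area preserving diffeomorphism of $\R^2$.

\noindent -- The \emph{exponents} $C,C',\dots$ are absolute constants. In particular they do not depend on $r$. The constants implied by $\lesssim$ and $O(\cdot)$, and the constant $c>0$, may depend on $r$ and on the order of the derivative being estimated, but on nothing else. The number $\de>0$ is always small enough in terms of $r$.

\noindent -- A $C^\infty$ map $u$ is \emph{tame} if $|D^ku|\lesssim\de^{-C(k+1)}$ for all $k\geq0$. Products and compositions of tame maps are tame. So are reciprocals, inverse maps and implicit functions, provided the quantity that has to be inverted is at least $\de^C$ in modulus.

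\noindent -- We use Moser's twist theorem \cite{M} in the following form. There are $\ell\geq2$ and $\varepsilon_0>0$ with this property. Let $F$ be an embedding of $\T\times[-1,1]$ in $\T\times\R$ such that every essential Jordan curve meets its image. Suppose that $F$ is $\varepsilon_0$-close in $C^\ell$ to $(\varphi,y)\mapsto(\varphi+b\pm y,y)$ for some $b\in\R$. Then $F$ has an essential invariant Jordan curve on which it is conjugate to an irrational rotation.

\section{Rigidity of the trapped orbits}

The three theorems follow from one statement.

\begin{thm}\label{rigid}
There is $r$ such that the following holds. Let $f$ be area preserving, of class $C^r$ and as in $(*)$. Suppose that some neighborhood $W$ of $0$ contains no invariant circle. Then there are a disc $B$ and a sequence $Q_n\to\infty$ such that $f^{Q_n}\to\Id$ uniformly on $K^+(B)\cup\La_0^+(B)$. This set contains no periodic point other than $0$.
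\end{thm}

The conclusion persists when $B$ is replaced by a smaller disc.

\begin{proof}[Proof that Theorem \ref{rigid} implies Theorem \ref{A}]
An invariant circle bounds an invariant disc. So if there are arbitrarily small invariant circles, no orbit other than $\{0\}$ accumulates on $0$. Otherwise, suppose that $f^n(x)\to0$ as $n\to+\infty$. Some iterate $y$ of $x$ lies in $\La_0^+(B)$. Then $y=\lim f^{Q_n}(y)=0$, and so $x=0$. For $n\to-\infty$, use $f^{-1}$.
\end{proof}

\begin{proof}[Proof that Theorem \ref{rigid} implies Theorem \ref{B}]
Take $B$ so small that Theorem \ref{rigid} applies to both $f$ and $f^{-1}$. We have $f(K^+)\subset K^+$, so the compact set $f(K^+)$ contains $f^{Q_n}(K^+)$ for all $n$. Letting $n\to\infty$ gives $f(K^+)=K^+$. Hence $K^+\subset K^-$, and the reverse inclusion is symmetric.

The last assertion of (1) is Birkhoff's argument. Let $K_n$ be the component of $0$ in $\bigcap_{j=0}^nf^{-j}(B)$. The $K_n$ decrease to $K$, and $K_{n+1}$ is the component of $0$ in $B\cap f^{-1}(K_n)$. Suppose that $K$ misses $\partial B$. Then so does $K_{n+1}$ for large $n$, which forces the continuum $f^{-1}(K_n)$ to be equal to $K_{n+1}$. Thus $K$ has the same area as $K_n$ for large $n$. Since $K$ is closed, it contains the interior of $K_n$, and hence a neighborhood of $0$.
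\end{proof}

\begin{proof}[Proof that Theorem \ref{A} implies Theorem \ref{C}]
An orbit that converges to $0$ lies in $\{H=0\}$, so we may assume that $\omega_1\omega_2<0$. By Birkhoff's normal form and Borel's lemma, there are smooth symplectic coordinates in which $H$ is the sum of a smooth function of $(I_1,I_2)$ and a function flat at $0$. Let $\theta_2$ be the angle conjugate to $I_2$.

On $\{H=0\}$, near the origin, $I_2$ is comparable to $I_1$. In this region the flat term and all its derivatives with respect to $(x_1,y_1,I_2,\theta_2)$ are $O(I_1^n)$ for every $n$. Hence $\{H=0\}\setminus\{0\}$ is locally a graph $I_2=P(x_1,y_1,\theta_2)$ over $(x_1,y_1)\neq0$. The function $P$ extends smoothly to $x_1=y_1=0$, and $P=-(\omega_1/\omega_2)I_1+O(I_1^2)$.

The angle $\theta_2$ moves at a speed close to $\pm\omega_2$. When it is taken as time, $(x_1,y_1)$ follows the periodic Hamiltonian $\pm P$. The period map is as in $(*)$ with $\alpha=\pm2\pi\omega_1/\omega_2$, and Theorem \ref{A} applies to it.
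\end{proof}

\section{Proof of Theorem \ref{rigid}}

From now on $W$ contains no invariant circle. Any Jordan curve $\Gamma$ that surrounds $0$ meets its image under any iterate of $f$, because the two curves enclose the same area. If $\Gamma$ is a minimal set of $f^M$, then so is $f(\Gamma)$, and therefore $f(\Gamma)=\Gamma$. Consequently,
\begin{equation}\label{nocurve}
\begin{gathered}
\text{no Jordan curve in $W$ that surrounds $0$}\\
\text{is a minimal set of an iterate of $f$.}
\end{gathered}
\end{equation}

\begin{definition}
A \emph{renormalization} is a triple $(\Psi,Q,R)$ with the following properties.
\begin{itemize}
\item $Q\geq1$ is an integer, and its \emph{angle} $\de=\dist(Q\alpha,2\pi\Z)>0$ satisfies $5\leq R\leq\de^{-1/20}$.
\item $\Psi:D_{R+1}\to W$ is a smooth embedding with constant Jacobian, and $\Psi(0)=0$.
\item $G=\Psi^{-1}\circ f^Q\circ\Psi$ is defined on $D_R$, and $\|G-\Id\|_{C^r(D_R)}\leq1/r$.
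\end{itemize}
\end{definition}

The map $G$ preserves area, fixes $0$, and satisfies $\tr DG(0)=2\cos\de$. Note that $G-\Id$ is not assumed to be small in terms of $\de$. The following proposition is the main step.

\begin{prop}\label{island}
There is an absolute constant $C\geq1$ with the following property. For every $L$ there are $r\geq50$ and $\de_0>0$ such that, for every renormalization of angle $\de<\de_0$, there is a smooth area preserving embedding $h:D_\rho\to D_{R-3}$, with $h(0)=0$ and $\de^5\leq\rho\leq R$, that satisfies:
\begin{enumerate}
\item $|D^kh|,\ |D^k(h^{-1})|\leq\de^{-Ck}$ for $1\leq k\leq r$;
\item $|G\circ h-h\circ\Rot_{\pm\de}|\leq\de^L$ on $D_\rho$, for one choice of the sign;
\item $|h(\Rot_tz)-h(z)|\leq\de^{1/3}$ for $|t|\leq\de$ and $z\in D_\rho$;
\item $h(\partial D_\rho)$ meets $\partial D_{R-3}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{rigid}]
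Let $a=4C+6$ and $L=26a$. These determine $r$ and $\de_0$, and we decrease $\de_0$ when necessary.

\medskip
\noindent{\bf Step 1: the next renormalization.}
Let $(\Psi,Q,R)$ have angle $\de<\de_0$, and let $h$ be given by Proposition \ref{island}. Put
$$\sigma=\de^a,\qquad\hat\rho=\rho/\sigma,\qquad\hat h(w)=h(\sigma w),\qquad g=\hat h^{-1}\circ G\circ\hat h .$$
The map $\hat h$ is $\de$-Lipschitz on $D_{\hat\rho}$. By (1) and (2), $g$ is defined on $D_{\hat\rho-1}$, where $|g-\Rot_{\pm\de}|\leq\de^{L-C-a}\leq\de^{24a}$. By the chain rule,
$$|D^rg|\lesssim\sigma^{r-1}\de^{-2Cr}\leq\de^{a(r/2-1)}\leq\de^{24a}.$$
Interpolation on unit discs gives $\|g-\Rot_{\pm\de}\|_{C^r}\lesssim\de^{24a}$. Now $\Rot_{\mp j\de}\circ g^j$ is a composition of $j$ maps, each of them $O(\de^{24a})$-close to the identity in $C^r$. Therefore
\begin{equation}\label{iterates}
\|g^j-\Rot_{\pm j\de}\|_{C^r(D_{\hat\rho-2})}\lesssim j\de^{24a}\qquad\text{for }1\leq j\leq\de^{-21a}.
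\end{equation}
By Dirichlet's principle there is $1\leq q\leq\de^{-21a}$ such that
$$\de':=\dist(q\de,2\pi\Z)\leq2\pi\de^{21a}.$$
Set
$$\Psi'=\Psi\circ\hat h,\qquad Q'=qQ,\qquad R'=\hat\rho-2 .$$
We have $\de^{-1}\leq\hat\rho\leq\de^{-a-1/20}$, so $5\leq R'\leq\de'^{-1/20}$. By \eqref{iterates},
$$\|g^q-\Id\|_{C^r(D_{R'})}\lesssim\de^{3a}+\de'R',$$
and so this norm is at most $1/r$. Hence $(\Psi',Q',R')$ is a renormalization of angle $\de'\leq\de^2$. Moreover $\operatorname{Lip}\Psi'\leq\de\operatorname{Lip}\Psi$.

\medskip
\noindent{\bf Step 2: trapped orbits remain in the domain.}
Let $E=K^+(B)\cup\La_0^+(B)$ for some disc $B$. Note that $f(E)\subset E$. We claim that
\begin{equation}\label{trap}
E\subset\Psi(D_{R-4})\quad\Longrightarrow\quad E\subset\Psi'(D_{R'-4}).
\end{equation}
Assume the first inclusion, and let $A=\{\hat\rho-7\leq|w|\leq\hat\rho-6\}$.

We first show that $E$ misses $\Psi'(A)$. By (4) there is $w_*\in\partial D_{\hat\rho}$ with $|\hat h(w_*)|=R-3$. Given $w\in A$, let $w'$ be its radial projection on $\partial D_{\hat\rho}$. For some $1\leq j\leq2\pi/\de+1$, the angle between $\Rot_{\pm j\de}w'$ and $w_*$ is at most $\de$. By \eqref{iterates} and (3),
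$$|\hat h(g^jw)-\hat h(w_*)|\leq8\de+\de^{1/3}<1 .$$
Thus $f^{jQ}(\Psi'(w))=\Psi(\hat h(g^jw))$ is not in $\Psi(D_{R-4})$, and so $\Psi'(w)\notin E$.

Let $V=\Psi'(D_{\hat\rho-7})$. The connected set $K^+(B)$ contains $0$ and misses $\partial V$, so it lies in $V$. Next let $x\in\La_0^+(B)$. Its forward orbit under $f^Q$ also accumulates on $0$. If $x\notin V$, this orbit contains a point $y\notin V$ with $f^Q(y)\in V$. Since $g(D_{\hat\rho-6})\supset D_{\hat\rho-7}$ and $f$ is injective, $y$ lies in $\Psi'(A)$. This is impossible because $y\in E$. Hence $E\subset V$, which proves \eqref{trap}.

\medskip
\noindent{\bf Step 3: conclusion.}
Choose $Q_0$ whose angle is less than $\de_0$, and take $R_0=5$ and $\Psi_0(w)=\varepsilon w$. As $\varepsilon\to0$, the map $\Psi_0^{-1}f^{Q_0}\Psi_0$ tends to $\Rot_{Q_0\alpha}$ in $C^r(D_5)$. So for small $\varepsilon$ this triple is a renormalization. Let $B=\Psi_0(D_1)$.

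Steps 1 and 2 produce renormalizations $(\Psi_n,Q_n,R_n)$ such that $E\subset\Psi_n(D_{R_n-4})$ and $\operatorname{Lip}\Psi_n\to0$. Their angles tend to $0$, so $Q_n\to\infty$. Since $|G_n-\Id|\leq1$, we get
$$\sup_E|f^{Q_n}-\Id|\leq\operatorname{Lip}\Psi_n\longrightarrow0 .$$

Finally, suppose that $x\in E\setminus\{0\}$ has period $p$. In the notation of Step 1 at stage $n$, write $x=\Psi'(w)$. Then $g^p(w)=w$. For large $n$ we have $|w|\geq1$, and hence $|\Rot_{\pm p\de}w-w|\geq\de/2$. This contradicts \eqref{iterates}.
\end{proof}

\section{Proof of Proposition \ref{island}}

The constants are chosen in the order $L$, $N$, $r$, $\de_0$, each depending on the previous ones. We first replace $G$ by a flow on the set
$$Z=\{x\in D_R:\ |G(x)-x|\leq\de^{1/6},\ |\tr DG(x)-2|\leq\de^{1/6}\}.$$
On this set $DG$ is almost unipotent, but it need not be close to the identity in terms of $\de$.

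\begin{Lem}\label{flow}
Given $N$, if $r$ is large enough, there is $H\in C^\infty(D_{R-2})$ with $H(0)=0$ and $\nabla H(0)=0$ such that:
\begin{enumerate}
\item $|D^kH|\lesssim1$ for $1\leq k\leq3$, and $|D^kH|\lesssim\de^{-k}$ for all $k\geq1$;
\item at every point of $Z\cap D_{R-3}$ we have $|\det D^2H|\lesssim\de^{1/12}$, and $|D^k(G-\Phi^1_H)|\leq\de^N$ for $0\leq k\leq\ell$.
\end{enumerate}
\end{Lem}

The origin belongs to $Z$. Comparing the traces of $DG(0)$ and $D\Phi^1_H(0)$ gives
$$\det D^2H(0)=\nu_0^2,\qquad\nu_0=\de+O(\de^{N-1}).$$
After conjugating $G$ by a reflection if necessary, we may assume that $D^2H(0)$ is positive definite. Its eigenvalues then lie between $c\de^2$ and $O(1)$. So there is $A\in SL(2,\R)$ with $\|A\|\lesssim\de^{-1/2}$ such that
\begin{equation}\label{center}
H(\de^{9/2}Aw)=\de^{10}\Big(\frac{\nu_0}{2\de}|w|^2+P(w)\Big)\qquad\text{for }|w|\leq10 .
\end{equation}
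Here $P$ vanishes to third order at $0$. By Lemma \ref{flow}(1), $P=O(\de^2)$ in every $C^k$ norm.

Let $U_e$ be the component of $0$ in $\{H\leq e\}$, and let $e_0=\de^{10}$. By \eqref{center}, $U_{e_0}$ contains a disc of radius $c\de^5$ and has diameter $O(\de^4)$. It is filled by closed orbits of period $(2\pi+o(1))/\de$, and $|\nabla H|\gtrsim\de^6$ on $U_{e_0}\setminus U_{e_0/2}$.

\begin{definition}
A number $e\geq e_0$ is \emph{good} if:
\begin{itemize}
\item[(a)] $U_e\subset D_{R-3}$;
\item[(b)] $U_e\subset Z$;
\item[(c)] $|\nabla H|\geq\de^{30}$ on $U_e\setminus U_{e_0}$;
\item[(d)] for $0<e'\leq e$, the period $T(e')$ of the orbit $\partial U_{e'}$ lies in $[\pi/\de,4\pi/\de]$.
\end{itemize}
\end{definition}

Under (a) and (c), the origin is the only critical point of $H$ in $U_e$. Hence $U_e$ is a disc, $H\geq0$ on it, and each $\partial U_{e'}$ is a single closed orbit. So (d) makes sense. The number $e_0$ is good.

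\begin{Lem}\label{iso}
If $e$ is good, there is an area preserving diffeomorphism $h:D_\rho\to U_e$ such that $h(0)=0$, both $h$ and $h^{-1}$ are tame, and
$$\Phi^t_H(h(z))=h(\Rot_{-t\nu(I)}z),\qquad I=|z|^2/2 .$$
Moreover, given $L'$, if $N$ is large enough then $|\nu'|\leq\de^{L'}$ on $[0,\rho^2/2]$.
\end{Lem}

The next lemma says that conditions (b), (c) and (d) improve themselves.

\begin{Lem}\label{improve}
Let $e$ be good, and suppose that $L'\geq4$ in Lemma \ref{iso}. Then $|\nabla H|\lesssim\de^{9/20}$ on $U_e$. Moreover the inequalities that define $Z$, and those in {\rm(c)} and {\rm(d)}, are strict on $U_e$.
\end{Lem}

\begin{proof}[Proof of Proposition \ref{island}]
Let $e_*$ be the supremum of the good numbers. It is finite because $H$ is bounded. The gradient bound in (c) passes to the limit, so $U_{e_*}$ is the closure of $\bigcup_{e<e_*}U_e$ and is bounded by a regular level curve. Thus $e_*$ is good. If $U_{e_*}$ did not meet $\partial D_{R-3}$, Lemma \ref{improve} would show that slightly larger numbers are good too. Hence $\partial U_{e_*}$ meets $\partial D_{R-3}$.

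Take $h$ from Lemma \ref{iso} with $e=e_*$. We have just proved (4). The bounds on $\rho$ follow by comparing areas. Tameness gives (1) with an absolute exponent $C$, because the implied constants are absorbed when $\de$ is small. Since $\nu(0)=\nu_0$, we have $\nu=\de+O(\de^{L'-1}+\de^{N-1})$. Together with Lemma \ref{flow}(2), this gives (2) when $L'=L+C+4$ and $N\geq L'$. Finally, (3) follows from $|X_H|\lesssim\de^{9/20}$ and $\nu\geq\de/2$.
\end{proof}

We now prove the three lemmas. The first proof uses the idea of recovering a vector field by interpolating finitely many iterates, which is due to Gelfreich and Vieiro \cite{GV}. We apply it to a closed one-form, so that the result is exactly Hamiltonian.

\begin{proof}[Proof of Lemma \ref{flow}]
For an area preserving map $F$, consider the one-form
$$\beta_F=\tfrac12(F-\Id)\wedge d(F+\Id).$$
It is closed, since $d\beta_F=dF_1\wedge dF_2-dx_1\wedge dx_2=0$.

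Let $\mu=\de^{1/24}$ and $m=24(N+1)+3\ell$, and take $r$ much larger than $m$. Let $c_0,\dots,c_m$ be the numbers such that $\sum c_jp(j)=p'(0)$ for all polynomials $p$ of degree at most $m$. The maps $G^j$, $j\leq m$, are defined on $D_{R-1}$. Define $H_0$ there by
$$dH_0=\sum_{j=0}^mc_j\beta_{G^j},\qquad H_0(0)=0 .$$
Then $\nabla H_0(0)=0$, and $|D^kH_0|\lesssim1$ for $1\leq k\leq r$. An affine change of variables multiplies both the forms $\beta$ and the area form by its determinant. So the vector field $X_{H_0}$ is given by the same recipe in every affine chart.

Fix $x_0\in Z\cap D_{R-3}$, and let $\tau=\tr DG(x_0)-2$, so that $|\tau|\leq\mu^4$. In a suitable orthonormal basis,
$$DG(x_0)-\Id=\begin{pmatrix}\tau/2&b\\b'&\tau/2\end{pmatrix},\qquad|b'|\leq|b|\lesssim1 .$$
Since $\det DG=1$, we have $bb'=\tau+\tau^2/4$, and so $|b'|\lesssim\mu^2$. Let $F$ be the map $G$ read in the chart $x=x_0+(\mu^2\xi_1,\mu^3\xi_2)$. The constant, linear and higher order terms of $F-\Id$ are all $O(\mu)$. That is, $\|F-\Id\|_{C^r(D_1)}\lesssim\mu$.

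By classical averaging (see \cite{N}), there is a Hamiltonian $S$ on $D_{1/2}$ such that
$$\|S\|_{C^{m+\ell+5}}\lesssim\mu,\qquad\|F-\Phi^1_S\|_{C^{\ell+2}}\lesssim\mu^{m+1}.$$
We recall the argument. Start with $S=0$ and $j=1$. Suppose that $F=\Phi^1_S\circ F_1$ with $F_1-\Id=O(\mu^j)$, and define $S_1=O(\mu^j)$ by $dS_1=\beta_{F_1}$. Then $F_1=\Phi^1_{S_1}+O(\mu^{2j})$, and hence $F=\Phi^1_{S+S_1}+O(\mu^{j+1})$. Each of the $m$ steps costs a bounded number of derivatives and a small part of the domain.

Let $\beta_t=\beta_{\Phi^t_S}$. Its $t$-derivative at $t=0$ is $dS$. Its $t$-derivative of order $m+1$ is $O(\mu^{m+1})$ in $C^{\ell+1}(D_{1/4})$, for $0\leq t\leq m$. Therefore
$$\sum c_j\beta_{F^j}=\sum c_j\beta_j+O(\mu^{m+1})=dS+O(\mu^{m+1})\qquad\text{in }C^{\ell+1}(D_{1/4}).$$
So in this chart $X_{H_0}=X_S+O(\mu^{m+1})$. It follows that the eigenvalues of $DX_{H_0}(x_0)$ are $O(\mu)$, and that $\Phi^1_{H_0}=F+O(\mu^{m+1})$ in $C^\ell(D_{1/8})$. Returning to the original coordinates costs at most a factor $\mu^{-3\ell}$. Thus $H_0$ satisfies (2), with $\de^{N+1}$ in place of $\de^N$.

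Finally, convolve $H_0$ with a smooth kernel at scale $\de$, of integral one and with vanishing moments of orders $1,\dots,r$. Let $H$ be the result minus its affine part at $0$. Then (1) holds, and $\nabla(H-H_0)=O(\de^{r-\ell-2})$ in $C^{\ell+1}$. So (2) persists.
\end{proof}

The first part of Lemma \ref{iso} is a quantitative form of action-angle coordinates.

\begin{SubLem}\label{aa}
If $e$ is good, there is $h$ as in the first sentence of Lemma \ref{iso}, and the function $\nu$ is tame.
\end{SubLem}

\begin{proof}
{\it Near the center.} We apply the isochore Morse lemma \cite{CV} in the chart \eqref{center}, and recall the construction in order to see that it is uniform. Morse's lemma gives coordinates, $C^\infty$-close to $w$, in which $H$ is a multiple of $|w|^2$. The area form then has a density $p$ close to $1$. Let $\bar p$ be the average of $p$ under rotations, and let
$$b=\frac1{2\pi}\int_0^{2\pi}t\,(p-\bar p)\circ\Rot_t\,dt,$$
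so that $\partial_\varphi b=p-\bar p$. The flow of $-b\,(\bar p+s(p-\bar p))^{-1}\partial_\varphi$, for $0\leq s\leq1$, preserves the circles and carries $\bar p$ to $p$. A radial change of variables then makes the density equal to $1$. All these maps are bounded in every $C^k$ norm. Undoing the scaling, we get tame action-angle coordinates $h_0$ on $U_{e_0}$, with a tame frequency.

{\it Away from the center.} On $U_e\setminus U_{e_0/2}$ let $X=X_H$ and $Y_0=\nabla H/|\nabla H|^2$. Both are tame. Since the flow preserves $X$ and $dH$,
$$D\Phi^t_H\,X=X\circ\Phi^t_H,\qquad D\Phi^t_H\,Y_0=(Y_0+s(t)X)\circ\Phi^t_H,$$
where $|s'|\leq|[X,Y_0]|/|X|\lesssim\de^{-60}$. Hence $|D\Phi^t_H|\lesssim\de^{-C}$ for $|t|\leq4\pi/\de$.

For $k\geq2$, the derivative $D^k\Phi^t_H$ solves the linearized equation with a source term. This term is a sum of products $D^jX\,(D^{k_1}\Phi_H^t,\dots,D^{k_j}\Phi_H^t)$ with $j\geq2$ and $\sum k_i=k$. Variation of constants and induction give $|D^k\Phi^t_H|\lesssim\de^{-C-C'(k-1)}$, if $C'$ is large compared with $C$. So the flow is tame for these times.

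Let $\gamma$ be an integral curve of $Y_0$ with $H(\gamma(e'))=e'$, for $e_0/2\leq e'\leq e$. It is tame. The period $T$ is tame by the implicit function theorem, applied to
$$\big\langle\Phi^T_H(\gamma(e'))-\gamma(e'),\,X(\gamma(e'))\big\rangle=0 .$$
The action $I(e')=\operatorname{area}(U_{e'})/2\pi$ has derivative $T/2\pi$. So it is tame, and so are its inverse and $\nu=2\pi/T$. The map
$$h_1(I,\varphi)=\Phi_H^{-\varphi/\nu(I)}\big(\gamma(e'(I))\big)$$
is tame and has Jacobian $1$.

On $U_{e_0}\setminus U_{e_0/2}$ we have, in symplectic polar coordinates, $h_0(I,\varphi)=h_1(I,\varphi+\psi(I))$ with $\psi$ tame. Multiplying $\psi$ by a tame cut-off function glues $h_0$ and $h_1$ into the required map $h$. Its inverse is tame because its Jacobian is $1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{iso}]
It remains to bound $\nu'$. We may assume that $L'$ is large compared with the exponents in Sublemma \ref{aa}. Suppose that $\kappa=|\nu'(I_0)|>\de^{L'}$ for some $I_0$, and let $\eta=\de^{2L'}$. Choose $I_1$ with $|I_1-I_0|\leq3\eta$ and $[I_1-2\eta,I_1+2\eta]\subset[\eta,\rho^2/2]$. Consider the chart
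$$(\varphi,y)\mapsto h\big(\sqrt{2(I_1+\eta y)}\,e^{i\varphi}\big),\qquad(\varphi,y)\in\T\times[-2,2].$$
The derivatives of order at most $\ell+1$ of this chart and of its inverse are $O(\de^{-CL'})$. In this chart $\Phi^1_H$ is
$$\mathcal S(\varphi,y)=(\varphi-\nu(I_1+\eta y),y).$$
By (b) and Lemma \ref{flow}(2), $G=\mathcal S+O(\de^{N-C'L'})$ in $C^\ell$ for $|y|\leq3/2$.

Let $M=\lceil1/(\eta\kappa)\rceil\lesssim\de^{-3L'}$. Since $\nu$ is tame, $\mathcal S^M$ is $o(1)$-close in $C^\ell$ to a map $(\varphi,y)\mapsto(\varphi+b\pm y,y)$. Moreover the derivatives of order at most $\ell+1$ of $\mathcal S^{\pm j}$, $j\leq M$, are bounded. Writing $\mathcal S^{-M}G^M$ as the composition of the maps $\mathcal S^{-j-1}G\mathcal S^j$, we get
$$G^M=\mathcal S^M+O(M\de^{N-C'L'})\qquad\text{in }C^\ell(\T\times[-1,1]).$$
Take $N>(C'+3)L'$. The map $G^M$ has the intersection property, because it is conjugate to a restriction of $f^{QM}$ and the essential curves surround $0$. Moser's theorem now gives a curve that contradicts \eqref{nocurve}.
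\end{proof}

\begin{proof}[Proof of Lemma \ref{improve}]
By Lemma \ref{iso}, $\nu=\de+O(\de^3)$, so the inequalities in (d) are strict. Also, since $T=2\pi/\nu$ and $de'/dI=\nu$,
\begin{equation}\label{Tprime}
|T'(e')|=2\pi|\nu'|/\nu^3\leq1\qquad\text{for }e_0\leq e'\leq e .
\end{equation}
We use repeatedly the following consequence of the definition of $U_e$.
\begin{itemize}
\item[($\dagger$)] A path in $D_{R-2}$ that starts in $U_e$, and along which $H\leq e$, stays in $U_e$. In particular $H\geq0$ along it, and it meets no critical point other than $0$.
\end{itemize}

\medskip
\noindent{\bf Claim 1.} {\it On $U_e$ we have $|\nabla H|\lesssim\de^{9/20}$ and $|\det D^2H|\lesssim\de^{1/5}$.}

\medskip
\noindent{\it Proof of Claim 1.}
The area of $U_e$ is $\int_0^eT\geq\pi e/\de$, and it is at most $\pi R^2$. Hence $e\leq\de^{9/10}$.

Let $x\in U_e$. On the segment of length $c|\nabla H(x)|$ that starts at $x$ in the direction $-\nabla H(x)$, the function $H$ decreases, by an amount $\gtrsim|\nabla H(x)|^2$. By ($\dagger$), $|\nabla H(x)|^2\lesssim e$.

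Let $\lambda$ be the smaller eigenvalue of $D^2H(x)$. Suppose that $\lambda<0$, and take an eigenvector $u$ for $\lambda$ with $\partial_uH(x)\leq0$. On the segment of length $c|\lambda|$ in the direction $u$, the function $H$ decreases, by an amount $\gtrsim|\lambda|^3$. So $|\lambda|\lesssim\de^{3/10}$ by ($\dagger$).

Suppose instead that $\lambda\geq\de^{1/5}$. Then $D^2H\geq\de^{1/5}/2$ on the disc of radius $c\de^{1/5}$ about $x$. Since $|\nabla H(x)|\lesssim\de^{9/20}=o(\de^{2/5})$, the function $H$ has an interior minimum in this disc. By convexity and ($\dagger$), this minimum is the origin. That contradicts $\det D^2H(0)=\nu_0^2$.

Thus $|\lambda|\lesssim\de^{1/5}$, and the claim follows.

\medskip
We have $|\Phi^1_H(x)-x|\lesssim|\nabla H(x)|$ and $D\Phi^1_H(x)=\exp DX_H(x)+O(|\nabla H(x)|)$. The matrix $DX_H$ has trace zero and determinant $\det D^2H$. So Claim 1 and Lemma \ref{flow}(2) give
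$$|G-\Id|+|\tr DG-2|\lesssim\de^{1/5}\qquad\text{on }U_e .$$
Hence the inequalities that define $Z$ are strict on $U_e$.

It remains to improve (c). Call $x\in U_e$ \emph{slow} if $H(x)\geq e_0$ and $v:=|\nabla H(x)|\leq2\de^{20}$.

\medskip
\noindent{\bf Claim 2.} {\it At a slow point, $D^2H$ has eigenvalues $\lambda_+$ and $-\lambda_-$ with $\de^2\lesssim\lambda_\pm\lesssim1$. If $u$ is a unit eigenvector for $-\lambda_-$, then $|\partial_uH|\geq\de^2v$.}

\medskip
\noindent{\it Proof of Claim 2.}
Suppose that $\det D^2H(x)\geq-\de^2$. Then $\|\exp(tDX_H(x))\|\lesssim\de^{-1}$ for $|t|\leq4\pi/\de$. The displacement $y(t)=\Phi^t_H(x)-x$ satisfies
$$\dot y=X_H(x)+DX_H(x)\,y+O(|y|^2).$$
Hence $|y(t)|\lesssim\de^{-2}\big(v+\sup_{[0,t]}|y|^2\big)$. By continuity, $|y|\lesssim\de^{18}$ during a whole period. This is absurd, because the orbit of $x$ encloses $U_{e_0}$, which contains a disc of radius $c\de^5$. So $\det D^2H(x)<-\de^2$, which proves the first assertion.

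Let $w_0=-D^2H(x)^{-1}\nabla H(x)$, so that $|w_0|\lesssim\de^{-2}v$. By the contraction principle, $H$ has a critical point $x+w$ with $w=w_0+O(\de^{-6}v^2)$. This point is a saddle.

Suppose that $|\partial_uH(x)|<\de^2v$. Then
$$-\langle\nabla H(x),w_0\rangle=\frac{v^2-(\partial_uH)^2}{\lambda_+}-\frac{(\partial_uH)^2}{\lambda_-}\gtrsim v^2 .$$
For $0\leq t\leq1$, Taylor's formula gives
$$H(x+tw)-H(x)=\Big(t-\frac{t^2}2\Big)\langle\nabla H(x),w_0\rangle+O(t\de^{-6}v^3)\leq0 .$$
So the saddle lies in $U_e$, which contradicts ($\dagger$). This proves the claim.

\medskip
Let $Y$ be any vector field with $dH(Y)=1$ on $\{x\in U_e:H(x)\geq e_0\}$. Its flux through $\partial U_{e'}$ is $T(e')$. By the divergence theorem and the coarea formula,
\begin{equation}\label{flux}
T'(e')=\int_0^{T(e')}\dv Y\big(\Phi^t_H(x)\big)\,dt,\qquad x\in\partial U_{e'} .
\end{equation}
We choose $Y$ so that all the passages near saddles contribute with the same sign.

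At slow points let $Y_1=u/\partial_uH$. This does not depend on the sign of $u$. The gap between the eigenvalues gives $|Du|\lesssim\de^{-2}$, and therefore
$$\dv Y_1=\frac{\dv u}{\partial_uH}-\frac{D^2H(u,u)+\langle\nabla H,Du\,u\rangle}{(\partial_uH)^2}=\frac{\lambda_-+O(\de^{-2}v)}{(\partial_uH)^2}\gtrsim\frac{\de^2}{v^2}.$$
Let $\chi$ be a fixed smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $Y_0=\nabla H/|\nabla H|^2$, put
$$Y=\chi(v/\de^{20})\,Y_1+\big(1-\chi(v/\de^{20})\big)Y_0 .$$
Where $v\leq\de^{20}$, we have $\dv Y\gtrsim\de^2/v^2$. Where $v\geq\de^{20}$, Claim 2 gives $|\dv Y|\lesssim\de^{-44}$.

Suppose now that $|\nabla H(x)|\leq\de^{30}$ at some $x\in U_e$ with $e'=H(x)\geq e_0$. By Gronwall's inequality, $v\lesssim\de^{30}$ along the orbit of $x$ during a unit of time. Then \eqref{flux} gives
$$T'(e')\geq c\de^{-58}-O(\de^{-45})>1 .$$
This contradicts \eqref{Tprime}. Hence the inequality in (c) is strict, and Lemma \ref{improve} is proved.
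\end{proof}

\end{document}
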